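\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coroalph}[theoalph]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Wandering components and attracting cycles]{Wandering \textsc{Fatou} components and attracting cycles in non-\textsc{Archimedean} dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  This paper identifies the source of wandering \textsc{Fatou} components in $p$-adic polynomial dynamics.
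  A polynomial over~$\C_p$ with finitely many attracting cycles has no wandering component.
  In contrast, a polynomial with infinitely many attracting cycles and a repelling one acquires a wandering component upon adding a suitable, arbitrarily small, constant.
\end{abstract}

\maketitle

\section{Introduction}
The ground field~$K$ has characteristic zero, is algebraically closed, and carries a nontrivial ultrametric norm~$|\cdot|$ for which it is complete.
The principal example is the completion~$\C_p$ of an algebraic closure of~$\Q_p$.
A \emph{ball} is a set of the form
\[
  B(x, r) := \{ z \in K : |z - x| \le r \},
\]
with~$x$ in~$K$ and~$r$ in~$\R_{>0}$, and~$\rad B$ denotes the radius of a ball~$B$.

Let~$f$ be a polynomial of degree ${d \ge 2}$ with coefficients in~$K$, and let~$\cK(f)$ be the set of points whose orbit is bounded.
If~$x$ is an interior point of~$\cK(f)$ and~$B(x, r)$ is the largest ball about~$x$ inside~$\cK(f)$, then the disk ${\{ z \in K : |z - x| < r \}}$ is the \emph{bounded \textsc{Fatou} component} of~$x$.
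These disks are the traces in~$K$ of the components of the \textsc{Berkovich} \textsc{Fatou} set other than the basin of infinity, and~$f$ sends each of them onto one of them; see \cite{Ben19,Riv03,Riv25}.
A component is \emph{wandering} if its successive images are all different.
A cycle of period~$n$ in~$K$ is \emph{attracting} if ${|(f^n)'| < 1}$ on it, and \emph{repelling} if ${|(f^n)'| > 1}$ on it.

Two theorems govern the \textsc{Fatou} set of a complex polynomial.
By \textsc{Fatou}'s, every attracting cycle attracts a critical point, so there are finitely many of them.
By \textsc{Sullivan}'s \cite{Sul85}, there is no wandering component.
Both fail over~$\C_p$: The polynomial~$z^p$ has infinitely many attracting cycles, and \textsc{Benedetto} \cite{Ben02} found polynomials with a wandering component.
The first result of this paper is that the second theorem can fail only when the first one does.

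\begin{theoalph}[No Wandering Domains]
  \label{t:no-wandering}
  A polynomial with coefficients in~$\C_p$ that has finitely many attracting cycles has no wandering \textsc{Fatou} component.
\end{theoalph}

Nothing is assumed about the critical points, about ramification, or about the field generated by the coefficients.
The hypothesis holds if and only if every attracting cycle attracts a critical point (Lemma~\ref{l:sinks}).
The second result shows that, in the presence of a repelling cycle, it is the right hypothesis.

\begin{theoalph}[Abundance of Wandering Domains]
  \label{t:abundance}
  Let~$f$ be a polynomial with coefficients in~$K$ that has infinitely many attracting cycles and at least one repelling cycle.
  Then there are arbitrarily small~$t$ in~$K$ for which ${f + t}$ has a wandering \textsc{Fatou} component.
\end{theoalph}

\begin{coroalph}
  \label{c:dichotomy}
  Consider the polynomials of a given degree over~$\C_p$ that have a repelling cycle.
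  Those with infinitely many attracting cycles form an open set, and those with a wandering \textsc{Fatou} component form a dense subset of this open set.
\end{coroalph}

The closest earlier results on the absence of wandering components are those of \textsc{Benedetto} and \textsc{Trucco}.
\textsc{Benedetto} \cite{Ben00} treated rational maps defined over a finite extension of~$\Q_p$ whose \textsc{Julia} set contains no recurrent critical point of local degree divisible by~$p$, and conjectured that the restriction on critical points is superfluous.
\textsc{Rivera-Letelier} \cite{Riv05b} showed that such critical points exist.
\textsc{Trucco} \cite{Tru14} treated tame polynomials, which have finitely many attracting cycles.
Theorem~\ref{t:no-wandering} allows wild ramification together with transcendental coefficients, and it allows wild recurrent critical points.

In the opposite direction, the examples of \cite{Ben02,Ben06} belong to the family ${az^p + (1 - a)z^{p + 1}}$ with ${|a| > 1}$.
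\textsc{Fern\'andez Lamilla} \cite{Fer05} showed that wandering components are dense in a certain open set of maps, and \textsc{Rivera-Letelier} \cite{Riv25} computed some of \textsc{Benedetto}'s components exactly, obtaining irrational disks.
It is also remarked in~\cite{Riv05b} that wandering components occur near \textsc{Misiurewicz} bifurcations of wild critical points.
\textsc{Benedetto}'s family satisfies the hypotheses of Theorem~\ref{t:abundance}: The fixed point~$1$ is repelling, and Lemma~\ref{l:sinks} applies to~$B(0, |a|^{-1/(p - 1)})$.
Theorem~\ref{t:abundance} parallels the appearance of wandering domains in \textsc{Newhouse} regions, for surface diffeomorphisms \cite{KS17} and for polynomial automorphisms of~$\C^2$ \cite{BB23}.

The results are limited to polynomials in characteristic zero.
They do not settle \textsc{Benedetto}'s conjecture for polynomials with infinitely many attracting cycles, because Theorem~\ref{t:abundance} gives no control on the field generated by~$t$.
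Nor is it proved here that a wandering component forces a repelling cycle.
For coefficients algebraic over~$\Q_p$, having a repelling cycle is equivalent to having a nonempty classical \textsc{Julia} set \cite{FNW26}.

\subsection{Strategy and organization}
In~\S\ref{s:main}, a compactness argument reduces Theorem~\ref{t:no-wandering} to the Main Theorem, which states that the images of a \textsc{Fatou} component cannot become arbitrarily small.
After the preliminaries in~\S\ref{s:preliminaries}, the Main Theorem is proved in~\S\ref{s:diameters}.
When there are finitely many attracting cycles, no ball is mapped over itself with derivative of norm less than one.
Applied to the closest returns of a wandering orbit, this bounds the derivative from below, provided the orbit keeps away from the critical points.
The main step is to show that it does (Proposition~\ref{p:approach}).
The approach to a critical point is measured by the balls that the orbit enters for the first time.
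The past of such a ball meets each critical point at most once, and the proof is an induction on the number of these encounters.

The proof of Theorem~\ref{t:abundance}, in~\S\ref{s:creation}, is independent of~\S\ref{s:diameters}.
It uses \textsc{Benedetto}'s idea \cite{Ben02} of alternating long contractions with long stays near a repelling point, adjusting the parameter at each stage.
The new ingredient is a transversality statement for an arbitrary polynomial (Proposition~\ref{p:transversality}), which replaces the explicit computations available in a specific family.

\section{Main Theorem}
\label{s:main}
This section states the Main Theorem and deduces Theorem~\ref{t:no-wandering} and Corollary~\ref{c:dichotomy}.

\begin{maintheo}
  Let~$f$ be a polynomial of degree at least two with coefficients in~$K$ that has finitely many attracting cycles.
  Then every bounded \textsc{Fatou} component~$U$ of~$f$ satisfies
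  \[
    \inf_{n \ge 0} \diam f^n(U) > 0.
  \]
\end{maintheo}

The hypothesis is automatic in residue characteristic zero, where wandering components do occur \cite{Tru15}.
So the passage to Theorem~\ref{t:no-wandering} has to use a property of~$\C_p$.

\begin{proof}[Proof of Theorem~\ref{t:no-wandering} from the Main Theorem]
  Suppose that~$U$ is a wandering component, and let ${\varepsilon > 0}$ be a lower bound for the diameters of the pairwise disjoint disks~$f^n(U)$.
  Choose a polynomial~$g$ with coefficients algebraic over~$\Q_p$ such that ${|g - f| < \varepsilon}$ on the bounded set~$\cK(f)$.
  Then ${g(f^n(U)) \subseteq f^{n + 1}(U)}$ for every~$n$.
  Let~$x$ be a point of~$U$ that is algebraic over~$\Q_p$.
  The points~$g^n(x)$ are at mutual distance at least~$\varepsilon$.
  But they lie in a bounded subset of a finite extension of~$\Q_p$, and such a set is relatively compact.
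\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:dichotomy}]
  Openness is part of Lemma~\ref{l:sinks}, the inclusion is Theorem~\ref{t:no-wandering}, and density follows from Theorem~\ref{t:abundance} because repelling cycles persist under perturbation.
\end{proof}

\section{Preliminaries}
\label{s:preliminaries}
The following facts are standard; see \cite[Chapter~3]{Ben19}.
Two balls are either disjoint or nested.
Let ${g(z) = \sum a_k (z - x)^k}$ be a nonconstant power series converging on ${B = B(x, \rho)}$.
The norm ${\|g\|_B := \sup_B |g|}$ is multiplicative and equals $\max_k |a_k| \rho^k$.
The image~$g(B)$ is a ball of radius $\max_{k \ge 1} |a_k| \rho^k$.
The largest~$k$ attaining this last maximum is the \emph{degree} $\deg_B g$, and every point of~$g(B)$ has $\deg_B g$ preimages in~$B$, counted with multiplicity.
Thus $\log \rad g(B(x, \rho))$ is a convex and piecewise affine function of~$\log \rho$, with right derivative $\deg_B g$.
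Every ball in~$g(B)$ is the image of a ball in~$B$.
The map~$g$ is \textsc{Lipschitz} on~$B$ with constant $\rad g(B) / \rad B$, so
\begin{equation}
  \label{eq:schwarz}
  \|g'\|_B \le \frac{\rad g(B)}{\rad B}.
\end{equation}
If~$h$ also converges on~$B$, then
\begin{equation}
  \label{eq:rouche}
  \|h - g\|_B < \rad g(B) \quad \text{implies} \quad h(B) = g(B).
\end{equation}
Finally, the ratio in~\eqref{eq:schwarz} is nondecreasing in~$\rho$.
Hence, if~$g$ is a polynomial and ${g(B) \supsetneq B}$, the balls~$g^n(B)$ exhaust~$K$.

The next lemma is the polynomial case of \textsc{Rivera-Letelier}'s characterization of the maps with infinitely many attracting cycles by inseparable periodic points \cite{Riv05a}.
A proof is included because of the role of item~$3$.

\begin{lemm}
  \label{l:sinks}
  For a polynomial~$f$ of degree at least two, the following are equivalent.
  \begin{enumerate}
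  \item $f$ has infinitely many attracting cycles.
  \item Some attracting cycle of~$f$ attracts no critical point.
  \item There are a ball~$B$ and ${n \ge 1}$ such that ${f^n(B) \supseteq B}$ and ${\|(f^n)'\|_B < 1}$.
  \item There are a ball~$E$ with radius in~$|K^\times|$ and ${n \ge 1}$ such that ${f^n(E) = E}$ and ${\|(f^n)'\|_E < 1}$.
  \end{enumerate}
  These properties are open among polynomials of a given degree.
\end{lemm}

\begin{proof}
  Item~$1$ implies item~$2$ because there are finitely many critical points.
  Assume item~$2$, let~$a$ be a point of the cycle, $n$ its period, and ${F := f^n}$.
  The ratio ${\rad F(B(a, \rho)) / \rho}$ tends to~$|F'(a)|$ as ${\rho \to 0}$ and to~$+\infty$ as ${\rho \to +\infty}$.
  Let~$\rho$ be the least radius at which it equals~$1$.
  All the points at distance less than~$\rho$ from~$a$ are attracted to~$a$, so none of them is a zero of~$F'$.
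  Therefore ${\|F'\|_{B(a, \rho)} = |F'(a)| < 1}$, which gives item~$3$.

  Assume item~$3$ and put ${F := f^n}$.
  Then ${\deg_B F \ge 2}$, since~\eqref{eq:schwarz} is an equality in degree one.
  Comparing \textsc{Taylor} coefficients shows that ${F(z) - z}$ has $\deg_B F$ zeros in~$B$.
  Let~$a$ be one of them.
  The ratio above is less than~$1$ for small~$\rho$ and is at least~$1$ at~$\rad B$.
  So there is a ball~$E$ with ${a \in E \subseteq B}$ and ${F(E) = E}$.
  Its radius is in~$|K^\times|$ because ${\deg_E F \ge 2}$, and item~$4$ follows.

  Assume item~$4$.
  By the same count, ${f^{nk}(z) - z}$ has at least~$2^k$ zeros in~$E$.
  They are attracting periodic points, and hence simple zeros.
  This proves item~$1$.
  Item~$4$ is an open condition by~\eqref{eq:rouche}.
\end{proof}

\section{Diameters of wandering components}
\label{s:diameters}
This section proves the Main Theorem.
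Let~$f$ and~$U$ be as in its statement, and denote by~$d$ the degree of~$f$.
It suffices to treat the case where~$U$ is wandering.
After replacing~$U$ by one of its images, no~$f^n(U)$ contains a critical point.
Choose a ball~$B(x_0, r)$ in~$U$, and put
\[
  x_n := f^n(x_0) \quad \text{and} \quad \Lambda_n := \log |(f^n)'(x_0)|.
\]
By~\eqref{eq:schwarz}, the disk~$f^n(U)$ contains~$B(x_n, r e^{\Lambda_n})$.
So the goal is to bound~$\Lambda_n$ from below, and for every critical point~$c$,
\begin{equation}
  \label{eq:floor}
  \log |x_n - c| - \Lambda_n \ge \log r.
\end{equation}

Suppose that a ball containing some~$x_n$ is mapped into itself by an iterate of~$f$.
Then finitely many balls contained in~$\cK(f)$ cover a tail of the orbit of~$x_0$, and the conclusion of the Main Theorem is immediate.
So assume from now on:
\begin{equation}
  \label{eq:no-trap}
  \text{if a ball~$A$ contains some~$x_n$ and meets~$f^k(A)$, with ${k \ge 1}$, then ${f^k(A) \supsetneq A}$.}
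\end{equation}
Fix a ball~$\Omega$ that contains~$\cK(f)$ and the critical points and satisfies ${f^{-1}(\Omega) \subseteq \Omega}$.
Sums over the critical points are taken with multiplicity.

\subsection{Closing a return}
A \emph{ball at time~$n$} is a ball~$B$ centered at~$x_n$.
For~$j$ in~$\{0, \ldots, n\}$, denote by~$B^{(j)}$ the ball at time~$j$ that~$f^{n - j}$ maps onto~$B$.
For a ball~$A$ at time~$j$, put
\[
  \kappa_j(A) := \log \frac{\|f'\|_A}{|f'(x_j)|} = \sum_c \log^+ \frac{\rad A}{|x_j - c|}
  \quad \text{and} \quad
  w(A) := \log \frac{\rad f(A)}{\|f'\|_A \rad A}.
\]
The first quantity records the critical points in~$A$, and the second measures wild ramification.
For every ball~$B$ at time~$n$ and every~$k$ in~$\{0, \ldots, n\}$, the definitions give
\begin{equation}
  \label{eq:balance}
  \log \frac{\rad B}{\rad B^{(k)}}
  =
  \Lambda_n - \Lambda_k + \sum_{j = k}^{n - 1} \left( \kappa_j(B^{(j)}) + w(B^{(j)}) \right).
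\end{equation}
The hypothesis on attracting cycles is used only in the following lemma.

\begin{lemm}
  \label{l:closing}
  If a ball~$B$ at time~$n$ contains~$x_k$ for some ${k < n}$, then
  \[
    \Lambda_n - \Lambda_k + \sum_{j = k}^{n - 1} \kappa_j(B^{(j)}) \ge 0
    \quad \text{and} \quad
    \sum_{j = k}^{n - 1} w(B^{(j)}) \le \log \frac{\rad B}{\rad B^{(k)}}.
  \]
\end{lemm}

\begin{proof}
  The ball~$B^{(k)}$ meets its image~$B$ under~$f^{n - k}$, so it is contained in~$B$ by~\eqref{eq:no-trap}.
  Lemma~\ref{l:sinks} then gives ${\|(f^{n - k})'\|_{B^{(k)}} \ge 1}$.
  By the chain rule and the multiplicativity of the norm, this is the first inequality.
  The second is equivalent to it by~\eqref{eq:balance}.
\end{proof}

\subsection{New balls}
A ball~$B$ at time~$n$ is \emph{new} if it contains none of $x_0, \ldots, x_{n - 1}$.
Its \emph{order} is the number of indices ${j < n}$ for which~$B^{(j)}$ contains a critical point.
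Given a critical point~$c$ and integers ${n \ge 1}$ and ${q \ge -1}$, let~$I_q(c, n)$ be the set of radii~$\rho$ for which~$B(x_n, \rho)$ contains~$c$, is new, and has order at most~$q$.
This set is either empty or a bounded interval with least element~$|x_n - c|$.
Denote by~$\ell$ the length with respect to~$d \log \rho$, and put
\[
  L_q(n) := \sum_c \ell(I_q(c, n)).
\]

\begin{lemm}
  \label{l:new}
  Let~$B$ be a new ball at time~$n$, of order at most~$q$.
  \begin{enumerate}
  \item For every ${j \le n}$, the ball~$B^{(j)}$ is new at time~$j$.
  \item The order of~$B$ is at most ${d - 1}$.
  \item If ${1 \le j < n}$, then ${\kappa_j(B^{(j)}) \le L_{q - 1}(j)}$.
  \end{enumerate}
\end{lemm}

\begin{proof}
  If~$B^{(j)}$ contained~$x_k$ with ${k < j}$, then~$B$ would contain~$x_{k + n - j}$.
  This proves item~$1$.
  If ${j < j'}$, then~$B^{(j')}$ does not contain~$x_j$, so it is disjoint from~$B^{(j)}$ by~\eqref{eq:no-trap}.
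  Since there are at most ${d - 1}$ critical points, item~$2$ follows.
  For item~$3$, let~$c$ be a critical point in~$B^{(j)}$.
  Then~$B^{(j)}$ is new and has order at most ${q - 1}$, so~$I_{q - 1}(c, j)$ contains the interval ${[|x_j - c|, \rad B^{(j)}]}$.
  Sum over~$c$.
\end{proof}

The following is the main step.

\begin{prop}
  \label{p:approach}
  For every ${q \ge -1}$, the series ${\sum_{n \ge 1} L_q(n)}$ converges.
\end{prop}

Its proof compares the values of~$w$ on two concentric balls.
As a ball~$A$ grows about a fixed center, $w(A)$ is a continuous and piecewise affine function of $\log \rad A$, with right derivative
\[
  \deg_A f - 1 - \#\{\text{critical points in~$A$, with multiplicity}\}.
\]
This number is at least~$-d$.
It is nonnegative unless~$A$ contains two distinct critical points, because in characteristic zero a critical point of multiplicity~$k$ has local degree ${k + 1}$.
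Let~$\Sigma$ be the set of balls in~$\Omega$ that contain two distinct critical points.
It is a finite union of segments $\{ B(c, \rho) : \rho_c \le \rho \le \rad \Omega \}$ with ${\rho_c > 0}$, so its total length~$\ell(\Sigma)$ is finite.
The next lemma shows that this length is spent only once along the whole orbit.

\begin{lemm}
  \label{l:loss}
  Let~$c$ be a critical point and let ${n_1 < n_2 < \cdots}$ be times such that ${\varepsilon_i := |x_{n_i} - c|}$ is smaller than~$|x_j - c|$ for every ${j < n_i}$.
  For ${n_i \le j < n_{i + 1}}$ and ${\rho \ge \varepsilon_{i + 1}}$, let~$A_j(\rho)$ be the ball at time~$j$ that~$f^{n_{i + 1} - j}$ maps onto~$B(c, \rho)$.
  Then, for every choice of~$\sigma_i$ in~$[\varepsilon_{i + 1}, \varepsilon_i]$,
  \[
    \sum_i \sum_{j = n_i}^{n_{i + 1} - 1} \max \left\{ 0, w(A_j(\sigma_i)) - w(A_j(\varepsilon_i)) \right\}
    \le
    2d \, \ell(\Sigma).
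  \]
\end{lemm}

\begin{proof}
  Consider radii~$\rho$ in~$[\varepsilon_{i + 1}, \varepsilon_i)$.
  The balls~$A_j(\rho)$ are contained in~$\Omega$, and the derivative of $\log \rad A_j(\rho)$ with respect to~$\log \rho$ is
  \[
    s_j(\rho) := \prod_{k = j}^{n_{i + 1} - 1} \left( \deg_{A_k(\rho)} f \right)^{-1}.
  \]
  By the preceding discussion, the~$i$-th term of the sum is at most
  \[
    d \int_{\varepsilon_{i + 1}}^{\varepsilon_i} \sum_{j : A_j(\rho) \in \Sigma} s_j(\rho) \, d \log \rho.
  \]
  Call~$j$ \emph{last for~$\rho$} if it is the largest index in~$[n_i, n_{i + 1})$ with ${A_j(\rho) \in \Sigma}$.
  Since~$f$ has degree at least two on every ball in~$\Sigma$, the integrand is at most twice its term of last index.
  Let~$\Sigma_j$ be the set of the balls~$A_j(\rho)$ such that~$j$ is last for~$\rho$.
  Then the whole sum is at most ${2d \sum_j \ell(\Sigma_j)}$, and it remains to show that the sets~$\Sigma_j$ are pairwise disjoint.

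  Suppose that ${A = A_j(\rho) = A_{j'}(\rho')}$ belongs to ${\Sigma_j \cap \Sigma_{j'}}$, where ${j < j'}$, and let~$i$ and~$i'$ be the indices corresponding to~$j$ and~$j'$.
  If ${i = i'}$, then ${A_{j'}(\rho) = f^{j' - j}(A)}$ meets~$A$ at~$x_{j'}$, so it contains~$A$ by~\eqref{eq:no-trap}.
  Hence~$A_{j'}(\rho)$ is in~$\Sigma$, although~$j$ is last for~$\rho$.

  If ${i < i'}$, put ${a := n_{i + 1} - j}$ and ${b := n_{i' + 1} - j'}$, so that
  \[
    f^a(A) = B(c, \rho), \quad f^b(A) = B(c, \rho'), \quad \text{and} \quad \rho' < \varepsilon_{i'} \le \varepsilon_{i + 1} \le \rho.
  \]
  If ${b > a}$, then~$f^{b - a}$ maps~$B(c, \rho)$ into itself, contrary to~\eqref{eq:no-trap}.
  If ${b \le a}$, then ${j + b \le n_{i + 1}}$ and ${|x_{j + b} - c| \le \rho' < \varepsilon_{i + 1}}$, contrary to the choice of~$n_{i + 1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:approach}]
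  The case ${q = -1}$ is trivial.
  Let ${q \ge 0}$ and assume the result for ${q - 1}$.
  Fix a critical point~$c$, and let ${n_1 < n_2 < \cdots}$ be the times ${n \ge 1}$ for which~$I_q(c, n)$ is nonempty.
  It must be shown that ${\sum_i \ell(I_q(c, n_i))}$ is finite, so assume there are infinitely many such times.
  The ball~$B(c, |x_{n_i} - c|)$ is new at time~$n_i$, so Lemma~\ref{l:loss} applies.
  With its notation, put
  \[
    X_i := \log \varepsilon_i - \Lambda_{n_i}.
  \]
  By~\eqref{eq:floor}, ${X_i \ge \log r}$.

  For each~$i$, choose~$\sigma_i$ in~$I_q(c, n_{i + 1})$.
  Then ${\varepsilon_{i + 1} \le \sigma_i < \varepsilon_i}$, because~$B(c, \sigma_i)$ does not contain~$x_{n_i}$.
  In the sums below, $j$ ranges over~$[n_i, n_{i + 1})$.
  Identity~\eqref{eq:balance} for the ball~$B(c, \sigma_i)$ at time~$n_{i + 1}$ reads
  \[
    \log \sigma_i - \Lambda_{n_{i + 1}}
    =
    \log \rad A_{n_i}(\sigma_i) - \Lambda_{n_i} + \sum_j \big( \kappa_j(A_j(\sigma_i)) + w(A_j(\sigma_i)) \big).
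  \]
  The larger ball~$B(c, \varepsilon_i)$ at time~$n_{i + 1}$ contains~$x_{n_i}$, so Lemma~\ref{l:closing} gives
  \[
    \log \rad A_{n_i}(\sigma_i) \le \log \rad A_{n_i}(\varepsilon_i) \le \log \varepsilon_i - \sum_j w(A_j(\varepsilon_i)).
  \]
  Combining these two relations with Lemma~\ref{l:new}(3),
  \[
    \log \frac{\sigma_i}{\varepsilon_{i + 1}}
    \le
    X_i - X_{i + 1} + \sum_j L_{q - 1}(j) + \sum_j \big( w(A_j(\sigma_i)) - w(A_j(\varepsilon_i)) \big).
  \]
  Sum over~$i$, apply Lemma~\ref{l:loss}, and take the supremum over the choices of~$\sigma_i$.
  The result is
  \[
    \sum_{i \ge 1} \ell(I_q(c, n_{i + 1}))
    \le
    X_1 - \log r + \sum_{j \ge 1} L_{q - 1}(j) + 2d \, \ell(\Sigma)
    < +\infty.
    \qedhere
  \]
\end{proof}

\subsection{Proof of the Main Theorem}
Put ${S_0 := \kappa_0(\Omega)}$ and, for ${j \ge 1}$, put ${S_j := L_{d - 2}(j)}$.
Given ${n \ge 1}$, let~$x_k$ be a point nearest to~$x_n$ among $x_0, \ldots, x_{n - 1}$, and consider the ball ${B := B(x_n, |x_n - x_k|)}$ at time~$n$.
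Every smaller ball at time~$n$ is new.
So items~$2$ and~$3$ of Lemma~\ref{l:new} give, by continuity, ${\kappa_j(B^{(j)}) \le S_j}$ for ${1 \le j < n}$.
This inequality also holds for ${j = 0}$, since ${B^{(0)} \subseteq \Omega}$.
By Lemma~\ref{l:closing},
\[
  \Lambda_n \ge \Lambda_k - (S_k + \cdots + S_{n - 1}).
\]
By induction on~$n$, it follows that ${\Lambda_n \ge - \sum_{j \ge 0} S_j}$.
This series converges by Proposition~\ref{p:approach}, which proves the Main Theorem.
\qed

\section{Creating wandering components}
\label{s:creation}
This section proves Theorem~\ref{t:abundance}.
Put ${f_t := f + t}$.
By Lemma~\ref{l:sinks}, after an affine change of coordinates and a rescaling of~$t$, there is ${m \ge 1}$ such that ${F := f^m}$ and ${E := B(0, 1)}$ satisfy
\[
  F(E) = E \quad \text{and} \quad \|F'\|_E < 1,
\]
and such that~$F$ has a repelling fixed point~$\beta$.
Let~$a$ be a fixed point of~$F$ in~$E$, and put ${F_t := f_t^m}$.
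For small~$t$ the displayed properties hold for~$F_t$, and~$\beta$ and~$a$ have analytic continuations~$\beta(t)$ and~$a(t)$.

Replacing~$f$ by~$f_t$, for a small~$t$ outside a countable set, assume the following.
\begin{enumerate}
\item[(G1)] No critical point of~$f$ is preperiodic.
\item[(G2)] The multiplier~$F_t'(a(t))$ has nonzero derivative at ${t = 0}$.
\end{enumerate}
Property~(G1) can be arranged because, for a critical point~$c$, the polynomials~$f_t^n(c)$ in~$t$ have pairwise distinct degrees.
For~(G2), it is enough to see that the multiplier is not constant.
If it were, a resultant would vanish identically in~$t$, and every~$f_t$ would have an attracting cycle.
But for large~$|t|$, every periodic point~$z$ of~$f_t$ satisfies ${|f(z)| = |t|}$, so ${|f'(z)| > 1}$ and every cycle is repelling.

\subsection{Motion of preimages}
Put ${e := \deg_E F \ge 2}$.
Choose ${\lambda < 1}$, and ${R > 1}$ in~$|K^\times|$, such that ${E^+ := B(0, R)}$ satisfies
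\[
  \|F'\|_{E^+} < \lambda \quad \text{and} \quad |F(z)| = |z|^e \text{ for } 1 < |z| \le R.
\]
The images of~$E^+$ exhaust~$K$, so some point~$y_0$ of ${E^+ \setminus E}$ is an iterated preimage of~$\beta$ under~$F$.
Put
\[
  Y_0 := \{ y_0 \}, \quad Y_{l + 1} := E^+ \cap F^{-1}(Y_l), \quad \text{and} \quad Y := \bigcup_{l \ge 0} Y_l.
\]
Each~$Y_l$ is nonempty and consists of points of norm~$|y_0|^{1/e^l}$.
By~(G1), every~$y$ in~$Y$ has an analytic continuation as an iterated preimage of~$\beta(t)$.
Denote by~$u(y)$ its derivative at ${t = 0}$.
With ${V := \partial_t F_t |_{t = 0}}$,
\begin{equation}
  \label{eq:motion}
  u(F(y)) = F'(y) u(y) + V(y) \quad \text{for every~$y$ in } Y \setminus Y_0.
\end{equation}

\begin{prop}
  \label{p:transversality}
  The function~$u$ is unbounded on~$Y$.
\end{prop}

The proof uses a theorem of \textsc{Ax} \cite{Ax70}: Let~$\cH$ be a complete ultrametric field of characteristic zero and residue characteristic ${p > 0}$, and let~$b$ be algebraic over~$\cH$.
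If all the conjugates of~$b$ are within~$\varepsilon$ of~$b$, then~$b$ is within $|p|^{-p/(p - 1)^2} \varepsilon$ of~$\cH$.
A tilde denotes reduction to the residue field.
Note that the residue characteristic of~$K$ is positive, since~$\widetilde{F}$ is nonconstant and has zero derivative.

\begin{proof}
  Let~$K\langle z \rangle$ be the algebra of power series converging on~$E$.
  The products~$z^k F(z)^j$, with ${0 \le k < e}$ and ${j \ge 0}$, form an orthonormal basis of it.
  Indeed, this is clear if~$F$ is replaced by its truncation to degree~$e$, which is at distance less than one from~$F$.
  Given~$g$ in~$K\langle z \rangle$, define~$\Pi g$ by letting ${(\Pi g) \circ F}$ be the part of the expansion of~$g$ with ${k = 0}$.
  The operator~$\Pi$ has norm one, so ${\alpha \mapsto \Pi(F' \alpha + V)}$ is a contraction of~$K\langle z \rangle$.
  Let~$\alpha$ be its fixed point and put
  \[
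    \cE := F' \alpha + V - \alpha \circ F,
    \quad \text{so that} \quad
    \Pi \cE = 0.
  \]
  Then ${\cE \neq 0}$.
  Otherwise, evaluating at~$a$ would give ${\alpha(a) = a'(0)}$, and differentiating at~$a$ would give ${F''(a) a'(0) + V'(a) = 0}$, contrary to~(G2).
  Multiply~$u$, $V$, and~$\alpha$ by a constant so that ${\|\cE\|_E = 1}$.
  Since ${\Pi \cE = 0}$,
  \begin{equation}
    \label{eq:obstruction}
    \widetilde{\cE} \notin \widetilde{K}[\widetilde{F}].
  \end{equation}
  Now replace~$\alpha$ by a polynomial at distance less than one from it.
  This makes~$\cE$ a polynomial and does not change~$\widetilde{\cE}$.

  Suppose that~$u$ were bounded.
  Then ${\widehat{u} := u - \alpha}$ is bounded on~$Y$, say by~$C_0$, and satisfies~\eqref{eq:motion} with~$\cE$ in place of~$V$.
  For ${N \ge 1}$, define the polynomial
  \[
    \cE_N := \sum_{j = 0}^{N - 1} \big( (F^{N - 1 - j})' \circ F^{j + 1} \big) \cdot (\cE \circ F^j).
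  \]
  Iterating the equation for~$\widehat{u}$ yields
  \begin{equation}
    \label{eq:branches}
    |\widehat{u}(F^N(v)) - \cE_N(v)| \le C_0 \lambda^N \quad \text{for all } l \ge 0 \text{ and } v \in Y_{l + N}.
  \end{equation}

  Fix a nonprincipal ultrafilter on~$\Z_{\ge 0}$, and let~$K^*$ be the complete valued field of bounded sequences in~$K$ modulo those that tend to zero along the ultrafilter.
  Choose~$y_l$ in~$Y_l$ for each~$l$, and let~$\zeta$ and~$b$ be the classes in~$K^*$ of~$(y_l)_l$ and~$(\widehat{u}(y_l))_l$.
  Since~$|y_l|$ decreases to~$1$, every polynomial~$g$ satisfies ${|g(\zeta)| = \|g\|_E}$.
  So~$\widetilde{\zeta}$ is transcendental over~$\widetilde{K}$, and the closure~$\cH$ of~$K(\zeta)$ has residue field~$\widetilde{K}(\widetilde{\zeta})$.

  The equation ${F^N(\omega) = \zeta}$ has all of its roots in~$K^*$, and each is the class of a sequence~$(v_l)_l$ with ${F^N(v_l) = y_l}$.
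  There are roots with ${|\omega| \le 1}$, and for such a root~$v_l$ is in~$Y_{l + N}$ for almost every~$l$.
  So~\eqref{eq:branches} gives
  \[
    |b - \cE_N(\omega)| \le C_0 \lambda^N.
  \]
  The same inequality holds for the conjugates of~$\omega$ over~$\cH$, since they have the same norm as~$\omega$.
  By \textsc{Ax}'s theorem, $b$ is within a constant multiple of~$\lambda^N$ of~$\cH$.
  As~$N$ is arbitrary, $b$ belongs to~$\cH$.

  Take~$N$ large and put ${\omega_1 := F^{N - 1}(\omega)}$, so that ${F(\omega_1) = \zeta}$.
  Since ${\|F'\|_E < 1}$, the formula for~$\cE_N$ gives ${|b - \cE(\omega_1)| < 1}$.
  Therefore~$\widetilde{\cE}(\widetilde{\omega}_1)$ belongs to ${\widetilde{K}(\widetilde{\zeta}) = \widetilde{K}(\widetilde{F}(\widetilde{\omega}_1))}$.
  As~$\widetilde{\omega}_1$ is transcendental over~$\widetilde{K}$, the polynomial~$\widetilde{\cE}$ is a rational function of the polynomial~$\widetilde{F}$, and hence a polynomial in~$\widetilde{F}$.
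  This contradicts~\eqref{eq:obstruction}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:abundance}}
\mbox{}

\smallskip
\noindent\textbf{1. Constants.}
There are ${C > 0}$ and~$\eta$ in~$(0, 1)$ such that, for all~$z$ and~$z'$ in~$E^+$ with ${|z - z'| \le \eta}$ and all~$t$ and~$t'$ of norm at most~$\eta$,
\begin{equation}
  \label{eq:contraction}
  |F_t(z) - F_{t'}(z')| \le \max \{ \lambda |z - z'|, C |t - t'| \}.
\end{equation}
By Proposition~\ref{p:transversality}, there is~$x$ in~$Y$ such that ${\nu := |u(x)|}$ is larger than~$C$.
Let~$y(t)$ be the continuation of~$x$ and let~$k_0$ be such that ${F_t^{k_0}(y(t)) = \beta(t)}$.
Put ${\gamma := |(F^{k_0})'(x)| > 0}$ and ${\mu := |F'(\beta)| > 1}$.
Choose~$\rho$ in~$|K^\times|$ so small that, for all small~$t$ and all ${M \ge 0}$,
\begin{equation}
  \label{eq:expansion}
  |F_t^{k_0 + M}(y(t) + s) - \beta(t)| = \gamma \mu^M |s|
  \quad \text{whenever} \quad
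  \gamma \mu^M |s| \le \rho.
\end{equation}
The images of ${W := B(\beta, \rho)}$ exhaust~$K$, so there is~$k_1$ with ${F^{k_1}(W) \supseteq E^+}$.
Put ${R' := \|F^{k_1}\|_W}$ and ${\theta := \eta / R' < 1}$.

Let~$\tau$ in~$|K^\times|$ be as small as desired.
In particular, require that ${\max\{\tau, C\tau\} < \eta}$ and that all~$t$ and~$t'$ in~$B(0, \tau)$ satisfy~\eqref{eq:expansion} and
\[
  |y(t) - y(t')| = \nu |t - t'| < 1, \quad |\beta(t) - \beta| < \rho, \quad \text{and} \quad \|F_t^{k_1} - F^{k_1}\|_W < 1.
\]
Choose integers ${M_0 < M_1 < \cdots}$ such that the numbers ${\delta_i := \rho / (\gamma \nu \mu^{M_i})}$ satisfy ${\delta_0 \le \tau}$ and ${\delta_{i + 1} \le \theta \delta_i}$.
Put ${m_i := k_0 + M_i + k_1}$.
By~\eqref{eq:expansion}, the analytic function ${G_i(t, s) := F_t^{m_i}(y(t) + s)}$ is bounded by~$R'$ on ${B(0, \tau) \times B(0, \nu \delta_i)}$.
So on this bidisk,
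\begin{equation}
  \label{eq:lipschitz}
  |G_i(t, s) - G_i(t', s')| \le \frac{R'}{\delta_i} \max \left\{ |t - t'|, \frac{|s - s'|}{\nu} \right\}.
\end{equation}

\smallskip
\noindent\textbf{2. Selection of the parameter.}
Put ${r := \theta \nu \delta_0}$.
The claim is that there are parameters~$t_i$ and increasing times~$n_i$, with ${t_0 = 0}$, ${n_0 = 0}$, and ${|t_{i + 1} - t_i| \le \delta_i}$, such that for all~$t$ in ${T_i := B(t_i, \delta_i)}$ and~$z$ in~$B(x, r)$,
\begin{equation}
  \label{eq:induction}
  |F_t^{n_i}(x) - y(t_i)| \le C |t - t_i|
  \quad \text{and} \quad
  |F_t^{n_i}(z) - F_t^{n_i}(x)| \le \theta \nu \delta_i.
\end{equation}
This is clear for ${i = 0}$.
Assume it for~$i$, and choose~$N$ so large that
\[
  \lambda^N R' / \delta_i \le C \quad \text{and} \quad \lambda^N \eta \le \theta \nu \delta_{i + 1}.
\]

Since ${\nu > C}$, the function ${s(t) := F_t^{n_i}(x) - y(t)}$ satisfies ${|s(t)| = \nu |t - t_i|}$ on~$T_i$.
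In particular, it is $\nu$-\textsc{Lipschitz} there.
By~\eqref{eq:expansion}, the function ${t \mapsto F_t^{n_i + k_0 + M_i}(x) - \beta(t)}$ maps~$T_i$ onto~$B(0, \rho)$.
For ${j \ge 0}$, put
\[
  \psi_j(t) := F_t^{n_i + m_i + j}(x).
\]
Two applications of~\eqref{eq:rouche} give ${\psi_0(T_i) = F^{k_1}(W) \supseteq E^+}$.
If~$\psi_j$ maps a ball in~$T_i$ onto~$E^+$, then, again by~\eqref{eq:rouche}, $\psi_{j + 1}$ maps that ball onto ${F(E^+) \supseteq E^+}$.
So there is a ball~$T$ in~$T_i$ such that ${\psi_j(T) \subseteq E^+}$ for every ${j \le N}$, with equality for ${j = N}$.
By~\eqref{eq:rouche}, the function ${t \mapsto \psi_N(t) - (y(t) - x)}$ also maps~$T$ onto~$E^+$, and so takes the value~$x$.
Hence there is~$t_{i + 1}$ in~$T$ with ${\psi_N(t_{i + 1}) = y(t_{i + 1})}$.
Put ${n_{i + 1} := n_i + m_i + N}$.

Let~$t$ be in~$T_{i + 1}$ and~$z$ in~$B(x, r)$.
Since ${\psi_0(t) = G_i(t, s(t))}$, inequalities~\eqref{eq:lipschitz} and~\eqref{eq:induction} give
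\[
  |\psi_0(t) - \psi_0(t_{i + 1})| \le \frac{R'}{\delta_i} |t - t_{i + 1}| \le \eta
  \quad \text{and} \quad
  |F_t^{n_i + m_i}(z) - \psi_0(t)| \le R' \theta = \eta.
\]
The points~$\psi_j(t_{i + 1})$ lie in~$E^+$ for ${j \le N}$, and so do all the points within~$\eta$ of them.
Therefore~\eqref{eq:contraction} yields, by induction on ${j \le N}$,
\[
  |\psi_j(t) - \psi_j(t_{i + 1})| \le \max \{ \lambda^j R' / \delta_i, C \} \, |t - t_{i + 1}| \le \eta
  \quad \text{and} \quad
  |F_t^{n_i + m_i + j}(z) - \psi_j(t)| \le \lambda^j \eta.
\]
For ${j = N}$, these inequalities are~\eqref{eq:induction} for ${i + 1}$.
This proves the claim.

\smallskip
\noindent\textbf{3. The limit.}
The parameters~$t_i$ converge to a parameter~$t$ that lies in every~$T_i$, and ${|t| \le \tau}$.
By~\eqref{eq:induction}, every~$z$ in~$B(x, r)$ satisfies
\[
  |F_t^{n_i}(z) - y(t)| \le \nu \delta_i,
\]
and the right side tends to zero.
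So~$B(x, r)$ is contained in~$\cK(f_t)$, and the orbit of~$x$ accumulates at~$y(t)$.
The point~$y(t)$ is not interior to~$\cK(f_t)$, because it maps to the repelling periodic point~$\beta(t)$.
If the \textsc{Fatou} component of~$x$ were not wandering, the orbit of~$x$ would lie in a finite union of bounded \textsc{Fatou} components.
Such a union is closed in~$K$ and contained in the interior of~$\cK(f_t)$, which is a contradiction.
So~$f_t$ has a wandering \textsc{Fatou} component.
Since~$\tau$ is arbitrarily small, Theorem~\ref{t:abundance} follows.
\qed

\end{document}
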